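\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[lem]{Set-up}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\vol}{vol}

\title{The dimension of the locus of curves mapping to a fixed variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a complex projective variety containing no uniruled surface, and let $v$ be the least canonical volume of a surface in $Y$. We show that the curves of genus $g$ mapping birationally into $Y$ form a locus of dimension $g-\sqrt{2vg}+O(1)$ in $\mathcal M_g$. This applies to very general hypersurfaces and to abelian varieties. For very general surfaces in $\PP^3$ we find the exact dimension when $g$ is large. We also prove an asymptotically sharp bound for covering families of subvarieties of any dimension, on varieties with generically finite canonical map.
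\end{abstract}

\maketitle

\section{Introduction}

This paper determines how large a family of subvarieties of given geometric genus in a fixed complex projective variety $Y$ can be. For curves, we are interested in the locus
\[
M^{bir}_{g,Y}=\{[C]\in\mathcal M_g \mid \text{some morphism } C\to Y \text{ is birational onto its image}\}.
\]
It is a countable union of constructible sets, and its dimension is the largest of their dimensions. Lam, Moretti and Passeri \cite[Theorem 1]{LMP} proved that $\dim M^{bir}_{g,Y}\le g-(d-2n)$ for a very general hypersurface $Y\subset\PP^{n+1}$ of large degree $d$, and raised the question of sharpness. We begin with this case.

\begin{thmIntr}\label{A}
Let $Y\subset\PP^{n+1}$ be a very general hypersurface of degree $d\ge 2n+1$, with $n\ge2$.
\begin{enumerate}
\item For all $g\ge2$ we have $\dim M^{bir}_{g,Y}\le\max\{0,\ g-\frac12(d-2n)(1+\sqrt{2g})\}$.
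\item There is an integer $v$ with $(d-2n)^2(d-2n+4)\le v\le d(d-4)^2$ such that
\[\dim M^{bir}_{g,Y}=g-\sqrt{2vg}+O(1)\qquad(g\to\infty).\]
\item If $n=2$ and $g$ is sufficiently large, then
\[\dim M^{bir}_{g,Y}=g-1+\binom{d-1}{3}-d(d-4)k,\]
where $k$ is the least positive integer with $dk(k+d-4)\ge 2g-2$.
\end{enumerate}
\end{thmIntr}

The formula in (2) holds for essentially every target. Write $\vol(X)$ for the volume of the canonical class of a resolution of $X$, and put
\[v(Y)=\min\{\vol(S)\mid S\subset Y\text{ an irreducible surface}\}\in\mathbb Z_{\ge0}.\]
Our main result is the following.

\begin{thmIntr}\label{B}
Let $Y$ be a projective variety of dimension $n\ge2$ containing no uniruled surface, and let $v=v(Y)$. Every family $B$ of irreducible curves of geometric genus $g$ in $Y$ satisfies
\[\dim B\le g+n-2-\sqrt{2vg}+c_nv,\]
where $c_n$ depends only on $n$. Moreover
\[\dim M^{bir}_{g,Y}=g-\sqrt{2vg}+O(1)\qquad(g\to\infty).\]
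\end{thmIntr}

The variety $Y$ may be singular and need not carry a top form. The remaining hypothesis is necessary, by Example \ref{ruled}.

The general theorem of \cite[Theorem 2]{LMP} concerns a covering family $B$ of subvarieties $H$ of codimension $r$ and geometric genus $g$ in a variety with a top form. It states that $g-\dim B\ge h^0(\omega_Y|_H)-r$. The right-hand side can stay bounded as $g$ grows. When $Y$ has enough top forms, we find the true size of the difference.

\begin{thmIntr}\label{C}
Let $Y$ be a smooth projective variety with generically finite canonical map, and let $2\le\ell\le\dim Y$. Let $v$ be the least volume of an $\ell$-dimensional subvariety through a very general point of $Y$. Every covering family $B$ of irreducible subvarieties of dimension $\ell-1$ and geometric genus $g$ satisfies
\[\dim B\le g-\ell\Big(\frac{v}{\ell!}\Big)^{1/\ell}g^{1-1/\ell}+O(g^{1-2/\ell}),\]
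with implied constant depending only on $Y$. For infinitely many $g$ there are families attaining this bound, up to the error term.
\end{thmIntr}

As in \cite{LMP}, the members of $B$ may have arbitrary singularities. The hypothesis on $Y$ cannot be weakened to ``of general type with a top form'' (Example \ref{product}).

For large families of curves generating an abelian variety of dimension $q$, the number of moduli is at most $g-q$ by \cite[Theorem 3.5]{LMP}. Here too the correction grows like $\sqrt g$ as soon as there are no small abelian subvarieties.

\begin{corIntr}\label{D}
Let $A$ be an abelian variety of dimension at least $2$. If $A$ has an abelian subvariety of dimension $1$ or $2$, then $\dim M^{bir}_{g,A}=g+O(1)$. Otherwise $v(A)>0$ and $\dim M^{bir}_{g,A}=g-\sqrt{2v(A)g}+O(1)$.
\end{corIntr}

\subsection{Motivations and earlier work}
The closest work is \cite{LMP}, whose contraction argument is our starting point. For hypersurfaces we use, as they do, the positivity theorems of Ein \cite{Ein} and Voisin \cite{Voisin}. An earlier bound for curves in abelian varieties is \cite[Proposition 5.2]{Marcucci}. Chen, Lazarsfeld and Moretti \cite{CLM} study a related problem, the invariants of families passing through many general points.

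If one fixes the degree instead of the genus, the question becomes that of the dimension of the Chow variety, studied by Eisenbud and Harris \cite{EH} and by Lehmann \cite{Lehmann}. In projective space the largest families of curves of high degree lie on planes. Theorem \ref{B} is a birational counterpart, in which surfaces of least volume take the place of planes. Its lower bound comes from families of nodal curves of the kind studied in \cite{CS}.

\smallskip
\textbf{Proofs.} Theorem \ref{C} is proved in Section \ref{s2}. We show that a large family consists of divisors on varieties of bounded degree. On these we count the conditions that a canonical divisor imposes on an adjoint linear system, with a version of Green's restriction theorem.

This reduction is not available for Theorem \ref{B}, since the canonical class need not control the degree. In Section \ref{s3} we show that for a large family of curves there are two possibilities. Either most deformations lie in one line subbundle of the normal bundle, and these integrate to an algebraic surface; or the curves are double covers of curves of small genus. We exclude the second by the minimal model program and a degeneration argument. The applications are in Section \ref{s4}.

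One step of Theorem \ref{B} uses a recent preprint of Xu \cite{Xu}, stated in \S\ref{double}. Theorems \ref{A} and \ref{C} and Corollary \ref{D} do not depend on it (Remark \ref{noXu}). The constant $c_n$ is not effective.

\section{Geometric genus of moving subvarieties and canonical volume}\label{s2}

\subsection{Preliminaries}
We work over $\CC$. A \emph{family} is an irreducible locally closed subset of a Chow variety whose members are integral. We freely shrink the base and make generically finite base changes. \emph{Genus} means geometric genus, and pullbacks of divisors are often left implicit.

\begin{setup}\label{setup}
Let $Z$ be smooth and projective, and let $B$ be a covering family of dimension $b$ of subvarieties of codimension $r\ge1$ and genus $g$. Let $H$ be the fiber of a simultaneous resolution over a general $t\in B$, and let $\cN$ be the cokernel of $T_H\to T_Z|_H$ modulo torsion. Then $V=T_tB$ injects into $H^0(\cN)$ and generates $\cN$ generically; see \cite[proof of Theorem 2.5]{LMP}.
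\end{setup}

The next lemma is \cite[Lemma 2.2]{LMP}, where it is traced to Mendes Lopes, Pardini and Pirola.

\begin{lem}\label{det}
Let $\mathbb K\supset\CC$ be a field and $V\subset\mathbb K^r$ a finite-dimensional $\CC$-subspace spanning $\mathbb K^r$. The determinants of $r$-tuples in $V$ span a $\CC$-space of dimension at least $\dim V-r+1$.
\end{lem}
\begin{proof}
Choose a complete flag of $\mathbb K^r$ spanned by elements of $V$, and let $V_1,\dots,V_r$ be the graded pieces of $V$. The product $V_1\otimes\dots\otimes V_r\to\mathbb K$ takes values in the span of the determinants. Its projectivized kernel misses the Segre variety, so its rank is at least $\sum(\dim V_i-1)+1$.
\end{proof}

In Set-up \ref{setup}, contraction with $r$ elements of $V$ defines a map $\omega_Z|_H\to\omega_H$. Hence
\begin{equation}\label{contr}
h^0(H,K_H-K_Z)\ge b-r+1\ge1.
\end{equation}

\begin{lem}\label{submod}
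Let $M$ be a divisor on a smooth projective variety and put $f(D)=h^0(M-D)$. Let $A$ be effective and put $\delta=f(0)-f(A)$.
\begin{enumerate}
\item If $E$ is base point free, then $f(E)-f(E+A)\le\delta$.
\item If $A_0$ is base point free and $A-A_0$, $qA_0-E$ are effective, then $f(kE)\ge f(0)-kq\delta$ for all $k\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $E$ with no component in common with $A$. Inside $H^0(M)$, the spaces $H^0(M-E)$ and $H^0(M-A)$ meet in $H^0(M-E-A)$, which gives (1). Applied to $A_0$, this yields $f(jA_0)-f((j+1)A_0)\le f(0)-f(A_0)\le\delta$. Summing gives (2).
\end{proof}

We abbreviate $\Psi_{\ell,e}(x)=\ell(e/\ell!)^{1/\ell}x^{1-1/\ell}$. The following is an asymptotic form of Green's restriction theorem \cite{Green} that takes the degree into account. Ruzsa \cite{Ruzsa} proved an analogous inequality for sumsets.

\begin{lem}\label{green}
Let $X$ be smooth and projective of dimension $\ell\ge1$, and let $X\to\PP^N$ be a morphism birational onto an image of degree $e$. Let $U$ be a space of sections of a line bundle, of dimension $x\ge1$, and let $D$ be the pullback of a general hyperplane. Then
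\[\dim U|_D\ge\Psi_{\ell,e}(x)-O(x^{1-2/\ell}),\]
with implied constant depending only on $\ell$ and $e$.
\end{lem}
\begin{proof}
Let $\ell=1$. It suffices to show that $\dim U|_D=e$ when $x>e(e-1)$. We argue as in Bol's bound for the rank of a web. Project to a plane curve of degree $e$, and let $p_1,\dots,p_e$ be its intersections with a line varying near a general line. These are local functions on the dual plane with pairwise non-proportional differentials. If $\dim U|_D<e$, there are holomorphic functions $a_i$, not all zero, with $\sum a_is(p_i)=0$ for all $s\in U$. After moving the base point, each $a_i$ is zero or a unit. Choose $s\neq0$ vanishing to order at least $e-1$ at the $e$ points of the base line. The lowest order term of the relation is then a nontrivial linear relation among the $j$-th powers of at most $e$ pairwise non-proportional binary linear forms, with $j\ge e-1$. This is impossible.

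Let $\ell=m+1\ge2$, and take further general hyperplane sections $D_1,D_2,\dots$. Put $U_j=U(-D_1-\dots-D_j)$, and let $y_j$ be the dimension of $(U|_D)(-D_1-\dots-D_j)$. By generality,
\[\dim U_j-\dim U_{j+1}=\dim U_j|_{D_{j+1}}=\dim U_j|_D\le y_j,\]
so $x\le\sum y_j$. The divisor $D$ is smooth and irreducible. By induction, if $y_j>0$ then
\[y_j-y_{j+1}\ge\max\{1,\ cy_j^{1-1/m}-c'y_j^{1-2/m}\},\qquad c=m(e/m!)^{1/m},\]
for a constant $c'$. Put $\Phi(y)=\frac{m}{(m+1)c}y^{1+1/m}+c''y$. For large $y$ and $\Delta=cy^{1-1/m}-c'y^{1-2/m}$ we have
\[\Phi(y)-\Phi(y-\Delta)\ge\Delta\,\Phi'(y-\Delta)\ge y-O(y^{1-1/m})+c''\Delta .\]
For bounded $y_j$ we use $y_j-y_{j+1}\ge1$ instead. Thus, if $c''$ is large, $\Phi(y_j)-\Phi(y_{j+1})\ge y_j$ for all $j$. Hence $x\le\Phi(y_0)$, and solving for $y_0=\dim U|_D$ gives the result.
\end{proof}

\subsection{The case of divisors}

\begin{prop}\label{div}
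Let $X$ be smooth and projective of dimension $\ell\ge2$, with generically finite canonical map and volume $w$. A family of divisors of genus $g$ and dimension $b\ge1$ satisfies
\[b\le g-\Psi_{\ell,w}(g)+O(g^{1-2/\ell}).\]
The implied constant is uniform when $X$ ranges over resolutions of members of a bounded family.
\end{prop}
\begin{proof}
Fix $A\in|K_X|$. After blowing up, the moving part $A_0$ of $|K_X|$ is base point free and big, and $X$ maps to its canonical model \cite{BCHM}. So there are an effective $\mathbb Q$-divisor $R$ and an integer $J>0$, with $JR$ integral, such that $L=J(A-R)$ defines a birational morphism and $L^\ell=J^\ell w$. Choose $E_0$ so ample that all the divisors
\[E_j=E_0+jA-\lceil jR\rceil,\qquad 0\le j\le J,\]
are base point free. Then $E_{j+1}\le E_j+A$ and $E_J=E_0+L$. Choose $q$ with $qA_0-E_0$ effective.

Let $X'\to X$ be an embedded resolution of a general member, with smooth strict transform $H$. Put $f(D)=h^0(X',K_{X'}+H-D)$. The adjunction sequence gives $f(0)=g+O(1)$. Twisting it by $-A$, and using \eqref{contr} and Serre duality, we get
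\[f(A)\ge h^0(H,K_H-A)-h^1(X',K_{X'}-A)\ge b-h^{\ell-1}(X,K_X).\]
So $\delta=f(0)-f(A)\le g-b+O(1)$, and it is enough to bound $\delta$ from below. We may assume that $g$ is large and that $\delta\le\Psi_{\ell,w}(g)$. Lemma \ref{submod}(2) then gives $f(E_0)=g+O(g^{1-1/\ell})$. By Lemmas \ref{submod}(1) and \ref{green},
\[J\delta\ge\sum_{j<J}\big(f(E_j)-f(E_{j+1})\big)=f(E_0)-f(E_0+L)\ge J\,\Psi_{\ell,w}(g)-O(g^{1-2/\ell}).\]

The constants depend only on $\ell,w,J,q$ and the numbers $h^i(K_X)$. In a bounded family, construct the data above at a geometric generic point and spread them out. Noetherian induction then gives uniformity.
\end{proof}

\subsection{Higher codimension}
We need a statement in the spirit of Halphen's theorem on space curves.

\begin{lem}\label{halphen}
Given $N$ and $a$, there is $s_0$ with the following property. Let $H$ be smooth and projective of dimension $m$, with $1\le m<N$, and let $H\to\PP^N$ be a morphism birational onto its image, with hyperplane class $E$. Suppose that $K_H-kE$ is effective for some $k\ge s_0$, and that $p_g(H)\le ak^{m+1}$. Then the image has degree greater than $k$, and lies on an irreducible variety of dimension $m+1$ and degree at most $s_0$.
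\end{lem}
\begin{proof}
Let $\Gamma\subset H$ be a general curve section and $P\subset\Gamma$ a general hyperplane section. Since $P$ moves, it imposes dependent conditions on $|K_\Gamma|$. As $K_\Gamma-kE$ is effective, $P$ also imposes dependent conditions on forms of degree $k$. In particular $\deg H>k$. We may now assume $N\ge m+2$.

Let $\bar H\subset\PP^{m+2}$ be a general projection, and put $j=\lfloor k/2\rfloor$. A plane complete intersection of type $(j_1,j_2)$ imposes independent conditions in every degree $\ge j_1+j_2-2$, and so do its subschemes. Hence $\bar H$ does not lie on two coprime forms of degree at most $j$. Let $s$ be the least degree of a form vanishing on $\bar H$. Such a form is irreducible, so it divides every form of degree $j$ vanishing on $\bar H$. Therefore
\[ak^{m+1}\ge p_g(H)\ge h^0(H,jE)\ge\sum_{0\le i<\min(s,j+1)}\binom{j-i+m+1}{m+1}.\]
For large $k$ this forces $s\le s_1$, where $s_1$ depends only on $a$ and $m$.

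Consider the common zero locus of all forms of degree $s_1$ on $\PP^N$ vanishing on $H$, and let $X$ be a component containing the image of $H$. Then $\deg X\le s_1^N$, so $\dim X>m$ for large $k$. If $\dim X\ge m+2$, a general projection maps $X$ dominantly to $\PP^{m+2}$. The cone over a hypersurface of degree $s_1$ containing $\bar H$ would then not contain $X$. Thus $\dim X=m+1$.
\end{proof}

\begin{proof}[Proof of the bound in Theorem \ref{C}]
After blowing up, the moving part $A_0$ of $|K_Y|$ is base point free. Fix $Y\subset\PP^N$ with hyperplane class $E$, and $q$ with $qA_0-E$ effective. An $\ell$-fold $X$ through a very general point is a general member of a covering family. By \eqref{contr}, $K_X-K_Y$ is effective on a resolution. So $X$ has generically finite canonical map and $\vol(X)\ge q^{-\ell}\deg X$. In particular the minimum $v$ exists and is positive.

Let $H$ be as in Set-up \ref{setup}. By \eqref{contr} we may assume that $g$ is large, and we may also assume $g-b\le\Psi_{\ell,v}(g)$. Then \eqref{contr} gives
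\[h^0(K_H)-h^0(K_H-K_Y)=O(g^{1-1/\ell}).\]
By Lemma \ref{submod}(2), $K_H-kE$ is effective for some $k$ at least a fixed positive multiple of $g^{1/\ell}$. Lemma \ref{halphen} places the general member on an $\ell$-fold $X$ of bounded degree. Since the member has degree greater than $k$, B\'ezout's theorem applied to the equations of $Y$ shows that $X\subset Y$.

These $\ell$-folds form a bounded family. Take a very general point of a component of the incidence variety $\{(t,X)\mid H_t\subset X\}$ dominating $B$. The corresponding $X$ passes through a very general point of $Y$, and contains a subfamily of $B$ of dimension $b-O(1)$. As $\vol(X)\ge v$, Proposition \ref{div} concludes the proof.
\end{proof}

\subsection{Examples and discussions}

\begin{ex}[Sharpness in Theorem \ref{C}]
Let $X$ be a resolution of a general member of a covering family of $\ell$-folds of volume $v$, and take $L$ and $J$ as in Proposition \ref{div}. For $j\gg0$, a general $H\in|jL|$ has genus $g=\chi(K_X+jL)+O(1)$ by Kawamata--Viehweg vanishing. Also $h^0(jL)=\chi(jL)$, because the canonical model has rational singularities. Riemann--Roch gives
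\[g=\frac{v(Jj)^\ell}{\ell!}+O(j^{\ell-1}),\qquad g-\dim|jL|=\frac{v(Jj)^{\ell-1}}{(\ell-1)!}+O(j^{\ell-2})=\Psi_{\ell,v}(g)+O(g^{1-2/\ell}).\]
Letting $X$ vary, we obtain covering families that attain the bound.
\end{ex}

\begin{ex}\label{product}
Let $Y=S_1\times S_2$, where $S_1$ is a surface of general type with $p_g=1$ and $S_2$ is a smooth quintic surface. For the divisors $S_1\times C$ with $C\in|jK_{S_2}|$ we have $g-\dim B=O(g^{1/2})$. The conclusion of Theorem \ref{C} would require the order $g^{3/4}$.
\end{ex}

\begin{ex}\label{ruled}
Suppose that $Y$ contains a surface birational to $\Gamma\times\PP^1$. Every double cover of $\Gamma$ maps birationally into it, so $\dim M^{bir}_{g,Y}\ge2g-O(1)$.
\end{ex}

\section{Curves on a variety without uniruled surfaces}\label{s3}

We use Castelnuovo's bound in the following form. If a curve of genus $g$ has a birational linear series of degree $e$ and dimension $\rho\ge2$, then
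\begin{equation}\label{cast}
g\le\sum_{i\ge1}\max\{0,\ e-1-i(\rho-1)\}\le\frac{e^2}{2(\rho-1)}.
\end{equation}
We also use bend-and-break \cite[II.5]{Kollar}: if a nonconstant map from a fixed curve of genus at least $2$ to a projective variety deforms while fixing the image of a point, then this image lies on a rational curve.

\begin{lem}\label{cliff}
In Set-up \ref{setup}, suppose that $H=C$ is a curve and that $Z$ is not uniruled. Put $\delta=g+r-1-b$. Then $0\le K_Z\cdot C\le2\delta$. If $L\subset\cN$ is a line subbundle and $V_L=V\cap H^0(L)$ is nonzero, then
\[\deg L\le2(\dim V_L-1)+2\delta.\]
\end{lem}
\begin{proof}
The class $K_Z$ is pseudoeffective \cite{BDPP}, so $K_Z\cdot C\ge0$. Extend $L$ to a complete flag of subbundles generically spanned by elements of $V$. The graded pieces $L_i$ receive nonzero graded pieces $V_i$ of $V$, and $\sum\deg L_i\le2g-2-K_Z\cdot C$. So $0\le\deg L_i\le2g-2$, and Clifford's theorem gives $\deg L_i-2(\dim V_i-1)\ge0$. The sum of these numbers is at most $2\delta-K_Z\cdot C$.
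\end{proof}

In \S\ref{hyp} and \S\ref{double} we assume that $Y$ has dimension $n$ and that $v(Y)>0$. All surfaces in $Y$ are then of general type. So curves of genus at most $1$ do not move in $Y$, and there are only countably many of them.

\subsection{Hyperelliptic curves}\label{hyp}

\begin{prop}\label{rooted}
Let $B$ be a family of curves in $Y$ whose normalizations are hyperelliptic of genus $\gamma\ge2$, with involution $\iota$. Let $\Sigma\subset Y$ be a finite union of points and rational curves. Suppose that the normalization $f:C\to Y$ of the general member has a point $c$ with $f(c),f(\iota c)\in\Sigma$.
\begin{enumerate}
\item We have $\dim B\le\gamma-1$.
\item If $\Sigma$ is finite and meets no curve of genus at most $1$, then $\dim B\le\gamma-2$.
\end{enumerate}
\end{prop}
\begin{proof}
We prove both statements by induction on $\gamma$. Put $\epsilon=1$ in case (1) and $\epsilon=2$ in case (2), and suppose that $\dim B\ge\gamma-\epsilon+1$. Let $\bar B$ be the closure of $B$ in the Chow variety. Let $\partial\subset\bar B$ be the constructible set of cycles with no component of genus $\gamma$.

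\smallskip
\emph{Step 1: $\dim\partial\le\gamma-\epsilon-1$, and $\partial$ is empty if this number is negative.}
Let $\Bbbk\subset\CC$ be a countable algebraically closed field of definition of $Y$, $\Sigma$ and $B$. All curves of genus at most $1$ are defined over $\Bbbk$. It suffices to bound the transcendence degree $\tau$ over $\Bbbk$ of a point $\Theta\in\partial$.

Apply stable reduction to the pointed maps $(f,f\iota):C\to Y\times Y$. We get $\Theta=f_*G$, where $G$ is a connected nodal curve of arithmetic genus $\gamma$ with an involution $\iota$. The quotient $G/\iota$ is a tree of rational curves, and there is a smooth point $c$ with $f(c),f(\iota c)\in\Sigma$. Root the tree at $c$.

Call a component of $G$ \emph{essential} if its image is a curve of positive genus. Such a component is $\iota$-invariant. Order the essential components $G_1,\dots,G_s$ by distance from the root, and let $R_j=f(G_j)$, of genus $\gamma_j<\gamma$. On the normalization $\tilde R_j$, the divisors $f(a)+f(\iota a)$ with $a\in G_j$ are linearly equivalent. So $\iota$ descends to an involution of $\tilde R_j$ with rational quotient, and this involution is determined by one of its orbits.

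Let $c_j,\iota c_j\in G_j$ be the points facing the root (these are $c,\iota c$ if $c\in G_j$). Put $\Bbbk_0=\Bbbk$, and let $\Bbbk_j$ be the algebraic closure of $\Bbbk_{j-1}(R_j,f(c_j),f(\iota c_j))$. Then $\tilde R_j$ and its involution are defined over $\Bbbk_j$, and $\Theta$ is defined over $\Bbbk_s$.

Walk from $G_j$ towards the root, stopping at the first essential component $G_i$, or at $c$ if there is none. Let $\{a,\iota a\}$ be the pair of points where we stop. The components crossed map to points or rational curves. So $f(c_j)$ and $f(\iota c_j)$ lie in a set $\Sigma_j$ which is the union of finitely many rational curves with $\{f(a),f(\iota a)\}$ if we stop at $G_i$, and with $\Sigma$ if we stop at $c$. If we stop at $c$, or if $a=\iota a$, then $\Sigma_j$ is defined over $\Bbbk_{j-1}$. Otherwise the pair $(f(a),f(\iota a))$ has transcendence degree at most one over $\Bbbk_i$.

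Each pair of this last kind gives a loop in the dual graph of $G$: follow the two lifts of the path from $G_i$ towards $G_j$ until they reach an invariant component. Different pairs give edge-disjoint loops. So the number of such pairs is at most the first Betti number $\beta$ of the graph.

Over a field of definition of $\Sigma_j$, the curve $R_j$ has transcendence degree at most $\gamma_j-1$. This holds by induction if $\gamma_j\ge2$, and by rigidity if $\gamma_j=1$. The points $f(c_j),f(\iota c_j)$ lie in the finite set $R_j\cap\Sigma_j$, so they add nothing. Hence
\[\tau\le\sum_j(\gamma_j-1)+\beta\le\gamma-s.\]
If $s=1$ no pair of the last kind occurs, and $\tau\le\gamma_1-1\le\gamma-2$. If $s=0$ then $\tau=0$. Thus $\tau\le\gamma-2$ in all cases.

In case (2) no rational curve meets $\Sigma$. So $s\ge1$, and all components between the root and $G_1$ are contracted. We may therefore take $\Sigma_1=\Sigma$, and $\gamma_1\ge2$. By induction $R_1$ contributes at most $\gamma_1-2$, and we get $\tau\le\gamma-3$.

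\smallskip
\emph{Step 2: the family is isotrivial.}
By Step 1, $\partial$ has codimension at least two. So two general points of $B$ lie on an irreducible complete curve in $\bar B\setminus\partial$. Along this curve every stable limit has a component of genus $\gamma$, hence is smooth. The moduli space of smooth hyperelliptic curves is affine, so the moduli are constant.

\smallskip
\emph{Step 3: conclusion.}
Put $e=3-\epsilon\le\dim B$. From a general subfamily of dimension $e$ we obtain a fixed curve $C$, a smooth projective $e$-fold $S$, a rational map $f:S\times C\dashrightarrow Y$ and a morphism $c:S\to C$. They satisfy $f_t(c(t)),f_t(\iota c(t))\in\Sigma$ for general $t$. Resolve $f$ by a sequence of smooth blow-ups $\mu:X\to S\times C$. Let $E$ be the pullback to $X$ of an ample divisor on $Y$, and let $A$ be the sum of the graphs of $c$ and $\iota c$.

Every point of $\mu^{-1}(A)$ is joined by a chain of rational curves to the strict transform of $A$, which maps into $\Sigma$. So the image of $\mu^{-1}(A)$ lies in the union of $\Sigma$ with countably many rational curves, and it lies in $\Sigma$ in case (2). In both cases it has dimension less than $e$, so $E^e\cdot\mu^*A=0$.

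Now $A$ is a pullback of the diagonal of $\PP^1\times\PP^1$. Hence, for general $a\in C$, it is linearly equivalent to $S\times\{a\}$ plus an effective divisor. Thus $E^e\cdot\mu^*(S\times\{a\})=0$, and $t\mapsto f_t(a)$ has positive-dimensional fibers. By bend-and-break, $f_t(a)$ lies on a rational curve for general $(t,a)$. These points sweep out a variety of dimension at least two, a contradiction.
\end{proof}

\subsection{Double covers}\label{double}
We need two results. The first follows from the ACC theorems of Hacon, McKernan and Xu \cite[Theorems 1.1 and 1.5]{HMX}.

\begin{itemize}
\item[(ACC)] There is a rational number $\eta\in(0,\frac12)$, depending only on $n$, with the following property. Let $F$ be a projective klt variety of dimension at most $2n$, and $\Delta\neq0$ a reduced $\mathbb Q$-Cartier divisor. Then the interval $(\frac12-\eta,\frac12)$ contains neither the log canonical threshold of $\Delta$, nor any $c$ such that $(F,c\Delta)$ is log canonical and $K_F+c\Delta\equiv0$.
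\end{itemize}

The second is Zheng Xu's theorem \cite[Theorem 1.1]{Xu}; see also Chen and Tseng \cite[Corollary 6.2]{CT}.

\begin{itemize}
\item[(Free)] The smooth locus of a klt Fano variety contains a complete free rational curve.
\end{itemize}

Our use of (ACC) follows the treatment of pseudoeffective thresholds in \cite[\S8]{DHP}.

\begin{prop}\label{covers}
Let $B$ be a positive-dimensional family of curves of genus $g$ in $Y$, whose normalizations are double covers of curves of genus $h$. Let $u\ge1$, and suppose that $\dim B\ge g-u$ and $h\le u$. Then $g\le c'_nu$, where $c'_n$ depends only on $n$.
\end{prop}
\begin{proof}
Let $f:C\to Y$ be a general member, with involution $\iota$ and quotient $D$. The maps $(f,f\iota)$ sweep out a variety $W\subset Y\times Y$, invariant under the exchange $\sigma$ of the factors. Both projections of $W$ have dimension at least two. So for a very general $(x,x')\in W$, neither $x$ nor $x'$ lies on a curve of genus at most $1$. In particular $W$ is not uniruled.

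Choose an equivariant resolution $\tilde W$ on which the fixed locus of $\sigma$ is a divisor. Then $X=\tilde W/\sigma$ is smooth, the branch divisor $\Delta$ is smooth, and $K_{\tilde W}$ is the pullback of $K_X+\frac12\Delta$. This class is pseudoeffective. The curves $D$ cover $X$. Lemma \ref{cliff} on $\tilde W$ and the Hurwitz formula give
\[(K_X+\tfrac12\Delta)\cdot D\le u+2n,\qquad \Delta\cdot D\ge2g+2-4h\ge2g-4u.\]
Put $c=\frac12-\eta$. If $K_X+c\Delta$ is pseudoeffective, then $\eta(2g-4u)\le u+2n$ and we are done. We assume that it is not, and derive a contradiction.

By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for $(X,c\Delta)$ ends with a Mori fiber space $X'\to X_0$. Let $F$ be a very general fiber and $\Delta_F$ the restriction of the transform of $\Delta$. The pair $(F,c\Delta_F)$ is klt, $-(K_F+c\Delta_F)$ is ample, and $K_F+\frac12\Delta_F$ is pseudoeffective. As the relative Picard number is one, $\Delta_F$ is ample and $K_F+c'\Delta_F\equiv0$ for some $c<c'\le\frac12$. By (ACC), the log canonical threshold of $\Delta_F$ is at least $\frac12$, and then $c'=\frac12$.

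So $F$ is a klt Fano variety with $\Delta_F\equiv-2K_F$. Normalizing $X'$ in $\CC(W)$ gives a double cover $T\to F$, with $T$ birational to a $\sigma$-invariant subvariety of $W$. By purity, it is \'etale over $F_{\rm reg}\setminus\Delta_F$.

By (Free) there is a free rational curve $R\subset F_{\rm reg}$, which we may take to be birationally parametrized. Put $e=-K_F\cdot R$. The deformations of $R$ through a very general point of $F$ form a family of dimension $e-2$. This point lies below a very general point $(x,x')\in W$, through which there is no curve of genus at most $1$. So the preimage of a general such deformation is irreducible, and its normalization $C_1$ is hyperelliptic of genus $\gamma\ge2$. There are at most $\Delta_F\cdot R=2e$ branch points, so $\gamma\le e-1$.

The map $C_1\to W$ has the form $(f_1,f_1\iota)$ and is birational onto its image. The curve $f_1(C_1)$ passes through $x$, so it has genus at least $2$. Its normalization is therefore hyperelliptic, and $f_1$ commutes with the hyperelliptic involutions. Hence $f_1$ is itself birational onto its image, and this image determines the deformation of $R$. We have found a family in $Y$ of dimension $e-2\ge\gamma-1$. This contradicts Proposition \ref{rooted}(2) with $\Sigma=\{x,x'\}$.
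\end{proof}

\begin{rem}\label{noXu}
In two cases the proof ends without (Free). The variety $T$ is not uniruled and $K_T\sim_{\mathbb Q}0$. The canonical class of a resolution is thus exceptional and pseudoeffective, hence effective. So $T$ has canonical singularities and Kodaira dimension zero. The first projection $p:T\dashrightarrow Y$ is nonconstant, and its image is not a curve of genus at most $1$.

If all subvarieties of $Y$ of dimension at least two are of general type, this is already a contradiction. Indeed, by additivity of the Kodaira dimension over a base of general type \cite{Viehweg}, $T$ dominates no positive-dimensional variety of general type.

If $Y$ is an abelian variety, then $p$ is a morphism. The map $p+p\sigma$ descends to $F$, so it is constant. Hence $p$ contracts the ample ramification divisor to a finite set. As $\dim T\ge2$, this makes $p$ constant, again a contradiction.
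\end{rem}

\subsection{The upper bound in Theorem \ref{B}}
Taking $c_n\ge\frac12$, we may assume $\dim B>0$. Let $Z$ be a resolution of the variety swept out by $B$. It is not uniruled, since $Y$ contains no uniruled surface. With the notation of Lemma \ref{cliff}, we must prove that
\begin{equation}\label{goal}
\delta\ge\sqrt{2vg}-c_nv .
\end{equation}
For $v=0$ this is Lemma \ref{cliff}, so let $v\ge1$. Fix $\varepsilon>0$, sufficiently small in terms of $n$. Since $\varepsilon g\ge\sqrt{2vg}-v/(2\varepsilon)$, we may assume that
\[\delta+n\le\varepsilon g\qquad\text{and}\qquad\delta^2\le2vg.\]

\smallskip
\emph{Step 1: a line subbundle with many sections.}
Let $C$ be very general. Choose a nonzero section in $V$ vanishing at $\lfloor(b-1)/r\rfloor$ points, and let $L\subset\cN$ be the line subbundle it spans. Then $\deg L\ge(g-1-\delta)/r$. Put $\rho=\dim V_L-1$. Since $\varepsilon$ is small, Lemma \ref{cliff} gives
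\[\rho\ge2\delta+2,\qquad\deg L\le2\rho+2\delta\le3\rho-2.\]
So the map $C\to\PP^\rho$ defined by $V_L$ has degree one or two onto its image. If the degree is two, the image has degree at most $\rho+\delta<2\rho$. By Clifford's theorem and Riemann--Roch its genus is at most $\delta$. This contradicts Proposition \ref{covers} with $u=\delta+1$.

Hence the map is birational, and \eqref{cast} gives $g\le\rho+4\delta+1$. Thus
\begin{equation}\label{big}
\dim V_L\ge g-4\delta,\qquad\dim V/V_L\le3\delta+r-1<\dim V_L-1.
\end{equation}
Only one line subbundle can satisfy \eqref{big}. So the spaces $V_L$ form a subbundle of $T_B$ over a dense open set.

\smallskip
\emph{Step 2: this subbundle is integrable.}
Choose analytic coordinates $(z,y_1,\dots,y_r)$ on $Z$ in which the curves are graphs $y=y(z,t)$ and $L$ is spanned by a vector $(1,e_2,\dots,e_r)$, with $e_i=e_i(z,t)$. Then $V_L$ is the common kernel of the maps $\theta_i(\xi)=\xi y_i-e_i\,\xi y_1$, which take values in functions of $z$. For vector fields $\xi,\zeta$ on $B$ lying in $V_L$ we compute
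\[\theta_i([\xi,\zeta])=(\xi e_i)(\zeta y_1)-(\zeta e_i)(\xi y_1).\]
Fix $t$, and let $\mathbb K$ be the field of meromorphic functions of $z$. The pairs $(\xi y_1,\xi e_i)$ form a $\CC$-subspace of $\mathbb K^2$ of dimension $\dim V_L$. Their determinants lie in $\theta_i(V)$, which has dimension less than $\dim V_L-1$ by \eqref{big}. By Lemma \ref{det} the pairs do not span $\mathbb K^2$. So all the determinants vanish, and $[\xi,\zeta]$ lies in $V_L$.

\smallskip
\emph{Step 3: a leaf sweeps out an algebraic surface.}
Let $t$ vary in a small leaf through a very general point of $B$. Near a general point, the map $(z,t)\mapsto(z,y(z,t))$ has rank two. Its image is a surface germ with coordinates $(z,y_1)$. As $\dim V_L\ge2$, the map $t\mapsto(y_1,\partial_zy_1)(z_0,t)$ is a submersion for general $z_0$. Fixing two different slopes, we obtain two transverse foliations of the germ by arcs of curves of $B$.

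Let $d_0$ be the degree of these curves in a projective embedding of $Z$. Take $kd_0+1$ arcs from each foliation. By B\'ezout's theorem, a form of degree $k$ vanishing at their $(kd_0+1)^2$ intersection points vanishes on the chosen arcs of the first foliation. It then vanishes on all arcs of the second. So the Zariski closure $S$ of the germ has Hilbert function $O(k^2)$, and $S$ is a surface. It contains a subfamily $B'\subset B$ of dimension at least $\dim V_L$, passing through a very general point of $B$.

\smallskip
\emph{Step 4: the estimate.}
The surface $S$ is birational to a surface in $Y$, so its minimal model $S_0$ has $K_{S_0}^2\ge v$. Take $C$ very general in $B'$, let $\kappa$ be the pullback of $K_{S_0}$ to $C$, and put $e=\deg\kappa$. Adjunction and the Hodge index theorem give $2g-2\le e^2/v+e$, so
\[e\ge\sqrt{2vg}-2v.\]
Lemma \ref{cliff} on $S_0$ and \eqref{big} give $e\le8\delta$. The series $|5\kappa|$ is birational, because $|5K_{S_0}|$ defines a birational morphism \cite{Bombieri}.

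Let $M$ be a line bundle on $C$ with $\deg M\le8\delta$ and $h^0(M)>0$. Then $|M+5\kappa|$ is birational, of degree at most $48\delta$ and dimension at least $h^0(M)+1$. By \eqref{cast},
\[h^0(M)\le(48\delta)^2/(2g)\le2304\,v.\]
This applies to $\kappa$. It also applies to $\det(\cN/L)$, whose degree is at most $2g-2-2\rho\le8\delta$ by Clifford's theorem for $L$. Using \eqref{contr} on $S_0$, Lemma \ref{det} for $\cN/L$, and Riemann--Roch, we find
\[b=\dim V_L+\dim V/V_L\le\big(g-1-e+h^0(\kappa)\big)+\big(h^0(\det(\cN/L))+r-2\big).\]
Therefore $\delta\ge e-4608\,v\ge\sqrt{2vg}-4610\,v$, which proves \eqref{goal}. \qed

\subsection{The lower bound in Theorem \ref{B}}
The following construction is standard.

\begin{lem}\label{nodal}
Let $S$ be a smooth projective surface, and let $E,F$ be base point free divisors with $|E|$ birational. Suppose that $0\le\nu\le\binom{j+2}2$ and $a\ge2j+3$, and put $L=aE+F$. Then a general member of $|L|$ singular at $\nu$ general points is integral, and its only singularities are nodes at these points. These curves form a family of genus $p_a(L)-\nu$ and dimension at least $\dim|L|-\nu$.
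\end{lem}
\begin{proof}
The set $P$ of points imposes independent conditions on forms of degree $j$ in the projective space of $|E|$. So its ideal is generated in degree $j+1$, and $\mathcal I_P^2((2j+2)E)$ is globally generated. Hence $\mathcal I_P^2(L)$ is globally generated and defines a birational map, and Bertini's theorem applies. Each node imposes at most three conditions and moves in two parameters.
\end{proof}

Let $S$ be the minimal model of a surface of volume $v$ in $Y$. By Riemann--Roch, a family of genus $g$ given by Lemma \ref{nodal} has dimension at least $g-K_S\cdot L-O(1)$. We obtain every large genus $g$ as follows.
\begin{itemize}
\item If $S$ is of general type, take $E=5K_S$, $F=0$, and $a$ minimal with $p_a(aE)\ge g$. Then $\nu=O(a)$, so the lemma applies, and $K_S\cdot L=\sqrt{2vg}+O(1)$.
\item If $S$ has Kodaira dimension $0$, do the same with $E$ very ample. Then $K_S\cdot L=0$.
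\item If $S$ has Kodaira dimension $1$, let $F_0$ be an elliptic fiber and $E$ very ample. Fix $a$ so large that the lemma allows every $\nu<aE\cdot F_0$, and take $F=kF_0$ with $k\gg0$. When $k$ increases by one, $p_a(L)$ increases by $aE\cdot F_0$, while $K_S\cdot L$ stays constant.
\end{itemize}
In each case the family has dimension at least $g-\sqrt{2vg}-O(1)$, and its general member maps birationally into $Y$. The fibers of its map to $\mathcal M_g$ have dimension at most two, since otherwise bend-and-break would make $S$ uniruled. This completes the proof of Theorem \ref{B}. \qed

\section{Applications to abelian varieties and general hypersurfaces}\label{s4}

\begin{proof}[Proof of Corollary \ref{D}]
An abelian variety contains no rational curve. By Ueno's theorem, a surface in $A$ fails to be of general type exactly when it is invariant under a positive-dimensional abelian subvariety. So $v(A)=0$ if and only if $A$ has an abelian subvariety of dimension $1$ or $2$. Now apply Theorem \ref{B}.
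\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1) and (2)]
Let $E$ be the hyperplane class. By Ein and Voisin (see \cite[proof of Proposition 3.8]{BDELU}), on a resolution $Z$ of any $t$-dimensional subvariety of $Y$ the class
\[K_Z-(d+t-2n-2)E\]
is effective. In particular all subvarieties of dimension at least two are of general type.

Suppose that a family $B$ of curves of degree $e$ sweeps out such a $Z$, with $t\ge2$. Lemma \ref{cliff} gives
\[\dim B\le g+t-2-\tfrac12(d-2n+t-2)e\le g-\tfrac12(d-2n)e.\]
Since $(e-1)(e-2)\ge2g$, we have $e\ge1+\sqrt{2g}$, and (1) follows.

For (2), apply Theorem \ref{B}. A smooth linear surface section has volume $d(d-4)^2$. Now let $S\subset Y$ be any surface, of degree $s$ and sectional genus $\pi$. Then
\[(d-2n+1)s\le2\pi-2\le s(s-3).\]
So $s\ge d-2n+4$, and $\vol(S)\ge(d-2n)^2s\ge(d-2n)^2(d-2n+4)$.
\end{proof}

\begin{rem}
Theorem \ref{B} also applies in the remaining degrees of \cite[Theorem 1]{LMP}, namely $d=2n-1,2n$ with $n\ge4$. There every surface in $Y$ has a top form by \cite{Voisin}, so none is uniruled.
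\end{rem}

\begin{proof}[Proof of Theorem \ref{A}(3)]
Here $\operatorname{Pic}Y=\mathbb ZE$. Put $v=K_Y^2$ and $p=p_g(Y)=\binom{d-1}3$. The asserted value is $b_0=g-1+p-kK_Y\cdot E$, which equals $g-\sqrt{2vg}+O(1)$.

\smallskip
\emph{Lower bound.} Apply Lemma \ref{nodal} with $L=kE$ and $\nu=p_a(L)-g=O(k)$. We get a family of dimension at least $\dim|L|-\nu=b_0$. Let $f:C\to Y$ be the normalization of a general member and $P$ its set of nodes. Tensor the sequence
\[0\to\omega_Y\to\mathcal I_P(K_Y+L)\to f_*\omega_C\to0\]
with $\Omega_Y$. We have $H^2(\Omega_Y\otimes\omega_Y)=H^0(T_Y)^\vee=0$. Since $P$ imposes independent conditions in degree $O(\sqrt k)$, Serre's theorems give $H^1(\Omega_Y\otimes\mathcal I_P(K_Y+L))=0$ for large $k$. By duality $H^0(f^*T_Y)=0$. So the family maps generically finitely to $\mathcal M_g$.

\smallskip
\emph{Upper bound.} Let $C$ be the normalization of a general member of a family of dimension $b\ge b_0$. Put $\kappa=K_Y|_C$ and $e=\deg\kappa$. The image of $C$ has arithmetic genus at least $g$, so $e\ge kK_Y\cdot E$. By \eqref{contr},
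\begin{equation}\label{last}
b\le g-1-e+h^0(\kappa).
\end{equation}
It therefore suffices to show that $h^0(\kappa)\le p$. Lemma \ref{cliff} gives $e=O(\sqrt g)$, so $h^0(\kappa)=O(1)$ by \eqref{cast}. Then \eqref{last} gives $e\le\sqrt{2vg}+O(1)$.

Suppose that $h^0(\kappa)>p$. For large $g$ the space $H^0(K_Y)$ injects into $H^0(\kappa)$. Adding one section, we map $C$ birationally onto a nondegenerate curve $C'\subset\PP^p$. Its projection from a point $o$ lies on the canonical embedding $Y\subset\PP^{p-1}$. The divisor $K_C-\lfloor(g-2)/e\rfloor\kappa$ has degree at least $g$, so it is effective. By Lemma \ref{halphen}, $C'$ lies on an irreducible surface $S$ of bounded degree. The projection of $S$ has bounded degree and shares a curve of large degree with $Y$, so it equals $Y$.

As $S$ lies in a bounded family and $C'$ has large degree, $C'$ lifts to a resolution of $S$ on which its canonical degree is $O(e)$. Adjunction and the Hodge index theorem give
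\[2g-2\le e^2/\deg S+O(e).\]
Hence $\deg S\le v$ for large $g$, and $v$ is the degree of $Y\subset\PP^{p-1}$. It follows that $o\notin S$ and that $S\to Y$ is finite and birational. Since $Y$ is smooth, this map is an isomorphism. But then $\mathcal O_S(1)=\omega_Y$ has only $p$ sections, whereas $S$ spans $\PP^p$. This contradiction completes the proof.
\end{proof}

\end{document}
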